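\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\newcommand{\dd}{\,{\rm d}}
\title{H\"older stability for the reconstruction of obstacles in a Navier--Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Recovering obstacles in a planar Stokes flow from boundary measurements is an exponentially ill-posed problem. We prove that, for the Navier--Stokes equations, the same problem is H\"older stable. The number and the shapes of the $\mathcal C^{1,1}$ obstacles are unknown, the fluid starts from rest, and it is driven and observed on an arbitrarily small arc of the boundary. The proof uses a hydrodynamic instability as an amplifier: a vortex pushed in through the boundary magnifies the exponentially weak signal sent by the fine details of the obstacles before this signal is measured.
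\end{abstract}

\section{Introduction}
A geometric inverse problem is severely ill-posed when details of size $\rho$ may leave in the data a trace that is exponentially small in a power of $1/\rho$. The detection of obstacles in a viscous fluid is usually placed in this category. For a planar Stokes flow, Munnier \cite{Mun} has turned it into a shape-from-moments problem and has derived direct reconstruction algorithms. He reports that numerical instabilities limit the number of usable measurements, and he leaves two questions open: the effect of noise, and that of measuring on a part of the boundary only.

In this work, we show that the exponential loss is tied to the Stokes approximation. It disappears, even with partial data, when the convective term is restored. We begin with the geometry and the measurements.

Let $\varOmega\subset\mathbb R^2\simeq\mathbb C$ be a $\mathcal C^\infty$ Jordan domain with boundary $\varGamma_0$ and outer normal $n$, and let $\varSigma$ be a nonempty open arc of $\varGamma_0$. For $r_0>0$, we call \emph{admissible} a nonempty union $\mathcal O\subset\varOmega$ of Jordan domains with disjoint closures such that $\dist(\mathcal O,\varGamma_0)\geqslant r_0$ and $\partial\mathcal O$ satisfies the interior and exterior disk conditions with radius $r_0$. Decreasing $r_0$, we may assume that $\varGamma_0$ satisfies these conditions with radius $2r_0$. The fluid occupies $\mathcal F=\varOmega\setminus\overline{\mathcal O}$ and obeys:
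\begin{equation}\label{NS}
\left\{\begin{aligned}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\quad \dv u&=0&&\text{in }(0,1)\times\mathcal F,\\
u&=0&&\text{on }(0,1)\times\partial\mathcal O,\\
u&=v&&\text{on }(0,1)\times\varGamma_0,\\
u&=0&&\text{at }t=0.
\end{aligned}\right.
\end{equation}
The viscosity and the duration are set to $1$ for convenience only. An \emph{input} is a smooth field $v$ on $[0,1]\times\varGamma_0$, supported in $(0,1]\times\varSigma$, whose flux vanishes at every time. For every input, System \eqref{NS} has a unique strong solution (see \cite{Tem}), and we measure the Cauchy force:
$$\varLambda_{\mathcal O}(v)=T(u,p)n\big|_{(0,1)\times\varSigma},\qquad T(u,p)=\nabla u+(\nabla u)^t-p\,{\rm Id}.$$
It is defined up to a field $c(t)n$, and $\|\cdot\|_\varSigma$ is the norm of $L^2((0,1)\times\varSigma)$ modulo such fields. We fix an integer $k\geqslant3$ and compare two measurement maps uniformly on bounded sets:
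\begin{equation}\label{delta}
\delta(\mathcal O_1,\mathcal O_2)=\inf\Big\{e>0\,:\,\|\varLambda_{\mathcal O_1}(v)-\varLambda_{\mathcal O_2}(v)\|_\varSigma\leqslant e\ \text{ for every input with }\|v\|_{\mathcal C^k}\leqslant 1/e\Big\}.
\end{equation}
For linear maps, this would be the square root of the operator norm of their difference.

\begin{problem}\label{pb}
Estimate the Hausdorff distance $d_H(\partial\mathcal O_1,\partial\mathcal O_2)$ in terms of $\delta(\mathcal O_1,\mathcal O_2)$.
\end{problem}

Identifiability is established in \cite{ACFKO,DFO}, and the severe ill-posedness of the Stokes problem is analyzed in \cite{BCD}. For stationary Stokes and Navier--Stokes flows, Ballerini \cite{Bal1,Bal2} has obtained estimates of log-log type from one measurement. Logarithmic estimates hold for cavities in a conductor \cite{ABRV,AR} and for rigid inclusions in a plate \cite{MRV}. The examples of \cite{Man,DR} show that, in linear elliptic problems of this kind, the logarithm cannot be removed even if all the measurements are available. To our knowledge, no better modulus has been obtained for obstacles of general shape in a viscous fluid. Our answer to Problem~\ref{pb} (Theorem~\ref{main} and Corollary~\ref{holder}) is that, for all admissible $\mathcal O_1$ and $\mathcal O_2$:
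\begin{equation}\label{goal}
d_H(\partial\mathcal O_1,\partial\mathcal O_2)\leqslant C\,\delta(\mathcal O_1,\mathcal O_2)^\alpha,
\end{equation}
where $\alpha>0$ depends only on $k$. Moreover, a number of inputs that is polynomial in $1/\rho$ is enough to distinguish $\mathcal O_1$ from all the obstacles at distance at least $\rho$. We also check that \eqref{goal} is false for the Stokes equations, stationary or not (Proposition~\ref{stokes}).

The proof proceeds as follows. First, we find linear flows around $\mathcal O_1$ and $\mathcal O_2$, with the same boundary values, whose strains differ by an exponentially small but controlled amount at a point close to $\varSigma$. We then carry a small unstable vortex to this point. Neither the vortex nor the flow that carries it is felt by the obstacles, so that no strong boundary layer appears. Next, we apply the linear flow in resonance with the unstable mode, after subtracting a potential flow that cancels it at the vortex if the obstacle is $\mathcal O_1$. In that case, the vortex stays circular. If the obstacle is $\mathcal O_2$, it deforms at an exponential rate and the deformation is eventually read on $\varSigma$.

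Carrying fluid through the boundary with a potential flow is an idea of Coron \cite{Cor}. The instability of shielded vortices is classical \cite{Fli}. Unstable vortices underlie the non-uniqueness results of \cite{Vis,ABC}, and we obtain ours by smoothing a two-step profile, as in \cite{CFMS}. Nonlinearity has been used as a tool in inverse problems, notably in \cite{KLU}, through the interaction of small solutions. Here it is the sensitivity of a large solution that is exploited.

As usual in stability estimates, the error in \eqref{delta} bears on the measured force, while the input is exact. This is essential to our proof, and we come back to it in the conclusion.

\paragraph{Conventions.} We write $x^\perp=(-x_2,x_1)$ and $B_r=B(0,r)$, and $\|\cdot\|$ is the $L^2$ norm. The constants $C,c>0$ depend only on $\varOmega,\varSigma,r_0,k$. The construction depends on a large integer $N$ through:
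\begin{equation}\label{param}
M=N^{14},\qquad h=M^{-8},\qquad R=N^{100},\qquad a=\frac{h}{8R},\qquad\kappa_0=\frac{R}{a^2}.
\end{equation}
The vortex will have size $a$, lie at a distance of order $h$ from $\varGamma_0$, and turn at a rate of order $\kappa_0$. The letter $P$ stands for a power of $N$ whose exponent depends only on $k$ and may change from line to line. A quantity is \emph{negligible} if it is $O(e^{-cM})$. For a smooth function, this includes the derivatives up to any fixed order. The usual elliptic estimates, in particular the $H^2$ estimate for the Stokes system in $\mathcal C^{1,1}$ domains \cite{AG}, are uniform over the admissible obstacles.

\section{The linear problem in non-primitive variables}\label{SEC:2}
We push $\varGamma_0$ outwards along an open arc $\varSigma'\Subset\varSigma$ to obtain a smooth Jordan domain $\widetilde\varOmega\supset\varOmega$ with $\widetilde\varOmega\cap\varGamma_0=\varSigma'$. We fix a disk $B^*\Subset\widetilde\varOmega\setminus\overline\varOmega$ and an arc $\varSigma''\Subset\varSigma'$.

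Let $\mathcal O_1,\mathcal O_2$ be admissible, with fluid domains $\mathcal F_1,\mathcal F_2$, and let $d=d_H(\partial\mathcal O_1,\partial\mathcal O_2)$. For a real $q\in\mathscr D(B^*)$ and $\real s>0$, we define $\psi_1(s)\in H^2_0(\widetilde\varOmega)$ and $\psi_2(s)\in\psi_1(s)+H^2_0(\varOmega)$ by requiring that $\psi_j$ be locally constant in $\mathcal O_j$ and that:
\begin{equation}\label{res}
s\int\nabla\psi_j\cdot\nabla\theta+\int\Delta\psi_j\,\Delta\theta=s\int q\,\theta
\end{equation}
for every $\theta$ locally constant in $\mathcal O_j$, taken in $H^2_0(\widetilde\varOmega)$ if $j=1$ and in $H^2_0(\varOmega)$ if $j=2$. These functions are holomorphic in $s$. The field $e^{st}\nabla^\perp\psi_j$ solves the time-dependent Stokes equations in $\mathcal F_j$ and vanishes on $\partial\mathcal O_j$. Its trace on $\varGamma_0$ is independent of $j$ and is supported in $\overline{\varSigma'}$.

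Dropping the second integral in \eqref{res} and replacing $H^2_0$ by $H^1_0$, we define in the same way the stream functions $\psi_j^\infty$ of the corresponding potential flows. They are harmonic in $\mathcal F_j$, have zero flux across each component of $\partial\mathcal O_j$, and are bounded in $W^{2,4}(\mathcal F_j)$. We set:
$$\varphi(s)=\psi_2(s)-\psi_1(s)\qquad\text{and}\qquad\varphi^\infty=\psi^\infty_2-\psi^\infty_1.$$

\begin{lemma}\label{pot}
There is a finite set $\mathscr Q\subset\mathscr D(B^*)$ with the following property. For every admissible pair, there exist $q\in\mathscr Q$ and a connected open set $\mathscr U\subset\mathcal F_1\cap\mathcal F_2$ such that $\sup_{\mathscr U}|\varphi^\infty|\geqslant cd$. The set $\mathscr U$ contains the collar $\{x\in\varOmega:\dist(x,\varGamma_0)<r_0/2\}$ and satisfies the disk conditions with radius $r_0/8$.
\end{lemma}
\begin{proof}
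For $y\in\partial\mathcal O_1$, the functional $q\mapsto\partial_n\psi_1^\infty(y)$ is not zero. Indeed, its kernel is the Poisson kernel of $\widetilde\varOmega\setminus\overline{\mathcal O_1}$ at $y$ plus a combination of the harmonic measures of the boundary components. It is harmonic and unbounded, so it cannot vanish on $B^*$.

Let $(q_i)$ be a sequence of $\mathscr D(B^*)$, dense in $L^2(B^*)$. If the lemma fails, there is for every $J$ a pair such that $\sup_{\mathscr U}|\varphi^\infty|<d/J$ for $q_1,\ldots,q_J$ and all the allowed sets $\mathscr U$. Along a subsequence, the obstacles converge in $\mathcal C^1$ to admissible ones. For each $q_i$, the functions $\psi_j^\infty$ then converge in $\mathcal C^1$ up to the boundary.

Assume that the two limit obstacles differ. In the limit, $\varphi^\infty=0$ in the collar, and we can choose $q_i$ such that $\psi_1^\infty$ is not constant. The harmonic conjugates of the $\psi_j^\infty$ have zero normal derivative on $\partial\mathcal O_j$ and the same Cauchy data on $\varGamma_0$. This is impossible, because one nontrivial pair of Cauchy data determines a system of insulating cavities \cite{AR}.

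Hence $d\to0$, both functions have the same limit $\psi$, and $\partial\mathcal O_2$ is a normal graph $\{y+g(y)n(y)\}$ over $\partial\mathcal O_1$, with $\max|g|=d$ and $n$ pointing into the fluid. We take $\mathscr U=\{x\in\varOmega:\dist(x,\mathcal O_1)>2d\}$. On each component of $\partial\mathcal O_1$, Taylor's formula gives:
$$\varphi^\infty\big(y+2d\,n(y)\big)=\text{constant}-g(y)\,\partial_n\psi_1^\infty(y)+o(d).$$
We may assume that points where $|g|=d$ converge to some $y_*$, and we choose $q_i$ with $\partial_n\psi(y_*)\neq0$. Since the flux is zero, $\partial_n\psi_1^\infty$ vanishes somewhere on the same component. The oscillation of $\varphi^\infty$ on $\partial\mathscr U$ is thus at least $d\,|\partial_n\psi(y_*)|-o(d)$, a contradiction.
\end{proof}

\begin{lemma}\label{layer}
For $q\in\mathscr Q$, $\real s>0$ and $|s|$ large, $\|\nabla(\psi_j(s)-\psi_j^\infty)\|\leqslant C|s|^{-1/4}$ and $\|\Delta\psi_j(s)\|\leqslant C|s|^{1/4}$.
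\end{lemma}
\begin{proof}
Let $\psi_j^\flat$ belong to the same affine space as $\psi_j$. Testing the equations for $\psi_j$ and $\psi_j^\infty$ with the conjugate of $e=\psi_j-\psi_j^\flat$ yields:
$$|s|^{1/2}\|\nabla e\|+\|\Delta e\|\leqslant C\big(|s|^{1/2}\|\nabla(\psi_j^\flat-\psi_j^\infty)\|+\|\Delta\psi_j^\flat\|\big).$$
We obtain $\psi_1^\flat$ by cutting off the difference between $\psi_1^\infty$ and its boundary values in a layer of width $|s|^{-1/2}$. Since $\psi_1^\infty$ is Lipschitz and $H^2$ in the fluid, the right-hand side is $O(|s|^{1/4})$. Let now $\chi_0$ be a cutoff supported in the collar and equal to $1$ near $\varGamma_0$. We obtain $\psi_2^\flat$ by modifying $\psi_2^\infty-\chi_0\psi_1^\infty$ in the same way and adding $\chi_0\psi_1(s)$.
\end{proof}

We fix $\lambda$ with $\real\lambda>0$, to be specified in Section~\ref{SEC:3}. From now on, $s=\kappa\lambda$ with $\kappa$ complex and $|\kappa/\kappa_0-1|\leqslant c$, so that $\real s>0$. The vorticity $\Delta\psi_j$ solves $(s-\Delta)\Delta\psi_j=0$ in the fluid, away from $B^*$. By the mean value formula for this equation, it gains a factor $e^{-cr\sqrt{|s|}}$ at distance $r$ from the walls and from $B^*$. Since $h\sqrt{|s|}\geqslant M$, it is negligible for $r\geqslant h/4$.

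The next result provides a point where the two flows differ, and around which this difference has a uniform size.

\begin{prop}\label{signal}
For $N$ large, there is a set $\mathscr G$ of at most $P$ triples $(q,\kappa,x_0)$, independent of the obstacles, with $q\in\mathscr Q$, $\kappa$ real, $|\kappa/\kappa_0-1|\leqslant3/N$, $x_0\in\varOmega$, $\dist(x_0,\varGamma_0)\geqslant h/2$ and $\dist(x_0,\varSigma'')\leqslant2h$, such that the following holds. If $d\geqslant N^{-1/2}$, then for one of these triples:
\begin{subequations}
\begin{gather}
H:=\max\big(|\partial_z^2\varphi(\kappa\lambda,x_0)|,|\partial_{\bar z}^2\varphi(\kappa\lambda,x_0)|\big)\geqslant\tfrac13e^{-N^2},\label{low}\\
\big|\nabla^2\varphi\big(\kappa(\lambda+i\xi),x\big)\big|\leqslant CH\qquad\text{for }|\xi|\leqslant N^{-6},\ |x-x_0|\leqslant hN^{-6}.\label{flat}
\end{gather}
\end{subequations}
\end{prop}
\begin{proof}
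Take $q$ and $\mathscr U$ from Lemma~\ref{pot}, and let $\mathscr U_r$ be the set of the points of $\mathscr U$ at distance more than $r$ from $\partial\mathscr U$. In $\mathscr U_{h/2}$, the functions $\partial_{\bar z}\partial_z^2\varphi$ and $\partial_z\partial_{\bar z}^2\varphi$ are negligible. Subtracting Cauchy transforms, we turn $\partial_z^2\varphi$ and $\partial_{\bar z}^2\varphi$ into a holomorphic and an antiholomorphic function of $x$, with a negligible change. Both remain holomorphic in $\kappa$. Let $F(\kappa,x)$ be the larger of their moduli. Then $\ln F$ is subharmonic in each variable, and $F\leqslant P$ by interior estimates.

We first claim that $F(\kappa_0,x_1)\geqslant e^{-N^2}$ at some point $x_1$ of the arc $\mathscr C\subset\varOmega$ parallel to $\varSigma''$ at distance $h$. The harmonic measure of $\mathscr C$ in $\mathscr U_{h/2}\setminus\mathscr C$ is at least $c$ at a fixed interior point facing this arc. By Harnack's inequality and the radial barrier in an interior disk, it is at least $c/N$ in $\mathscr U_{1/N}$. If the claim were false, the two-constants theorem would give $|\nabla^2\varphi|\leqslant Pe^{-cN}$ in $\mathscr U_{1/N}$. By Lemma~\ref{layer} and interior estimates, $\varphi^\infty$ would be within $1/N$ of an affine function on this set. As $\varphi^\infty$ is uniformly Lipschitz and vanishes on $\varGamma_0$, we would get $|\varphi^\infty|\leqslant C/N$ in $\mathscr U$. This contradicts Lemma~\ref{pot}.

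We now maximize
$$F(\kappa,x)\exp\big(-N^3(|\kappa/\kappa_0-1|+|x-x_1|/h)\big)$$
over the real $\kappa$ with $|\kappa/\kappa_0-1|\leqslant c$ and over $|x-x_1|\leqslant h/4$. We measure distances in the variables $\kappa/\kappa_0$ and $x/h$. A maximum point lies within $2/N$ of $(\kappa_0,x_1)$, and the value $F_0$ of $F$ there is at least $e^{-N^2}$. Within distance $N^{-3}$ of this point, $F\leqslant e^2F_0$ for real $\kappa$. We apply the two-constants theorem in $\kappa$, in the two half-disks of radius $N^{-3}$. For complex $\kappa$ and for $x$ within distance $N^{-5}$, it gives:
$$F\leqslant e^2F_0\,(P/F_0)^{CN^{-2}}\leqslant CF_0.$$
By Cauchy's estimates, $F\geqslant F_0/2$ within distance $N^{-6}$. It suffices to take for $\mathscr G$ the product of $\mathscr Q$ with a grid of mesh $N^{-7}$ in $\kappa/\kappa_0$ and $x/h$.
\end{proof}

\section{An unstable vortex}\label{SEC:3}
In this section and the next, the variables are $(\tau,\zeta)\in\mathbb R\times\mathbb C$. For a radial function $\varPsi\in\mathscr D(B_2)$, we set $V=\nabla^\perp\varPsi$ and $Z=\Delta\varPsi$. Let $L^2_0$ be the space of the functions of $L^2(B_2)$ with zero mean. The Biot--Savart operator $K=\nabla^\perp\Delta^{-1}$ maps $L^2_0$ boundedly into $L^2(\mathbb R^2)$ and compactly into $L^2(B_2)$. The linearized Euler operator on $L^2_0$ is:
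$$\mathscr L\omega=-V\cdot\nabla\omega-K\omega\cdot\nabla Z.$$
For a smooth function $\theta$, two integrations by parts give:
\begin{equation}\label{mom}
\int(\mathscr L\omega)\,\theta=-\int(V\otimes K\omega+K\omega\otimes V):\nabla\nabla^\perp\theta.
\end{equation}

\begin{prop}\label{vortex}
One can choose $\varPsi$ so that $\mathscr L$ has an eigenvalue $\lambda$ with $\gamma:=\real\lambda\in(1/8,1/6)$ and $\imag\lambda<-1/8$, with an eigenfunction $\omega_\lambda$ and a bounded linear form $\ell$ such that, for real $\omega$ and $\tau\geqslant0$:
\begin{equation}\label{semi}
\big\|e^{\tau\mathscr L}\omega-2\real\big(e^{\lambda\tau}\ell(\omega)\,\omega_\lambda\big)\big\|\leqslant Ce^{\tau/9}\|\omega\|.
\end{equation}
Moreover, $\int\omega_\lambda\zeta^2=0$ and $\int\omega_\lambda\bar\zeta^2\neq0$, and there is $c_*\neq0$ such that:
\begin{equation}\label{couple}
\ell(-\nabla^\perp\theta\cdot\nabla Z)=c_*\,\partial_\zeta^2\theta(0)\qquad\text{for every $\theta$ harmonic in }B_2.
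\end{equation}
\end{prop}
\begin{proof}
Let $Z$ be the convolution of $\frac32\mathbf 1_{B_1}-\frac12\mathbf 1_{B_{\sqrt3}}$ with a narrow, radially nonincreasing mollifier. It has zero mean, so $Z=\Delta\varPsi$ with $\varPsi$ as above. It decreases by $3/2$ in a short interval around $r=1$ and increases by $1/2$ in a short interval around $r=\sqrt3$. The angular velocity $\varpi$ of $V$ is close to $1/2$ on the first interval and to $0$ on the second.

The operator $\mathscr L$ is a compact perturbation of the generator of a unitary group. Its spectrum in $\{\real\mu>1/10\}$ therefore consists of finitely many eigenvalues of finite multiplicity, and $e^{\tau\mathscr L}$ is $O(e^{\tau/9})$ on the complementary spectral subspace \cite[Chapters IV and V]{EN}. We look for these eigenvalues in each angular mode $e^{im\vartheta}$. By conjugation, we may assume that $m\geqslant0$.

For $m=0$, $\mathscr L$ vanishes. For $m=1$, identity \eqref{mom} shows that an eigenfunction satisfies $\int\omega\bar\zeta=0$. Its stream function then vanishes for $r\geqslant2$. It also solves a second-order differential equation that is regular for $r>0$, since $\mu+i\varpi\neq0$. It is therefore zero.

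For $m\geqslant2$, the generalized eigenfunctions have the form $g(r)Z'(r)r^{-1}e^{im\vartheta}$ with $g$ continuous, and $\mathscr L$ acts on $g\in L^2(|{\rm d}Z|)$ by:
$$\mathscr L_mg(r)=-im\varpi(r)g(r)-\frac i2\int\Big(\frac{\min(r,r')}{\max(r,r')}\Big)^mg(r')\dd Z(r').$$
Only the interaction between the two intervals contributes to the self-adjoint part of $\mathscr L_m$. The norm of this part is thus at most $\frac12(3^{-1/2}+o(1))^m\sqrt{3/4}$. For a narrow enough mollifier, this is less than $1/10$ for all $m\geqslant3$.

Let $m=2$. Taking the cumulated variation of $Z$ as a variable, we identify $L^2(|{\rm d}Z|)$ with $L^2(0,2)$. As the mollifier shrinks, $\mathscr L_2$ converges in norm. On the functions that take a constant value on each of the two intervals, the limit acts by the matrix:
$$-i\begin{pmatrix}1/4&1/12\\-1/4&1/4\end{pmatrix},$$
and it is skew-adjoint on their orthogonal complement. This matrix has the eigenvalues $\pm\sqrt3/12-i/4$, and $(1,i\sqrt3)$ is an eigenvector for the plus sign. Hence $\mathscr L_2$ has exactly one eigenvalue $\lambda$ with real part larger than $1/10$. It is simple and close to $\sqrt3/12-i/4$, which proves \eqref{semi}.

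The corresponding eigenfunction $g_\lambda$ satisfies $\int r^2g_\lambda\dd Z\to\frac32(i\sqrt3-1)\neq0$ and $\int g_\lambda^2\dd Z\to-3$. The first integral is a multiple of $\int\omega_\lambda\bar\zeta^2$. Since $\mathscr L_2$ is symmetric for the bilinear form $\int g\tilde g\dd Z$, we have $\ell(g)=\int gg_\lambda\dd Z/\int g_\lambda^2\dd Z$ on this mode, and $\ell$ vanishes on the other modes. For $\theta=\zeta^2$, the function $-\nabla^\perp\theta\cdot\nabla Z$ corresponds to $g=2ir^2$, whence \eqref{couple}.
\end{proof}

\section{The effect of the viscosity and of the walls}\label{SEC:4}
Let $1/(2R)\leqslant\varepsilon\leqslant2/R$, and let $\chi\in\mathscr D(B_2)$ be radial and equal to $1$ in $B_1$. For $-1\leqslant\tau\leqslant9N^{13}$, we define:
$$V_\tau=\nabla^\perp\big(\chi(\cdot/\sqrt R)\,e^{\varepsilon(\tau+1)\Delta}\varPsi\big)\qquad\text{and}\qquad Z_\tau=\curl V_\tau.$$
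This flow is circular, and the cutoff acts only on a Gaussian tail. It therefore solves the Navier--Stokes equations with viscosity $\varepsilon$, up to a negligible error. Furthermore:
\begin{equation}\label{drift}
|\nabla^l(V_\tau-V)|\leqslant CN^{-87}(1+|\zeta|)^{-3}\qquad(l=0,1,2).
\end{equation}
We now show that its response to a weak external flow $y$ is governed by $\mathscr L$, whatever the shape of the distant walls.

\begin{prop}\label{robust}
Let $\mathscr O\supset B_{2R}$ be a bounded $\mathcal C^{1,1}$ domain, $\sigma>0$ and $0<T\leqslant9N^{13}$. Let $w$ be a strong solution on $(0,T)$ of:
$$\partial_\tau w-\varepsilon\Delta w+V_\tau\cdot\nabla w+w\cdot\nabla V_\tau+\nabla p=-Z_\tau y^\perp+G,\qquad\dv w=0,\qquad w|_{\partial\mathscr O}=0.$$
Assume that $\dv y=0$ and $|y|\leqslant C\sigma e^{\gamma\tau}|\zeta|$ in $B_{2\sqrt R}$, that $\|w(0)\|_{H^1}\leqslant\varepsilon\sigma$, and that $\|G\|_{L^2((0,\tau)\times\mathscr O)}\leqslant\varepsilon\sigma e^{\gamma\tau}$ for $\tau\leqslant T$. Let $\omega^0$ solve $\partial_\tau\omega^0=\mathscr L\omega^0-y\cdot\nabla Z$ with $\omega^0(0)=0$. Then, for $\tau\leqslant T$:
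$$\|w(\tau)\|\leqslant CN^{13}\sigma e^{\gamma\tau}\qquad\text{and}\qquad\|w(\tau)-K\omega^0(\tau)\|_{L^2(B_2)}\leqslant CN^{-24}\sigma e^{\gamma\tau}.$$
\end{prop}
\begin{proof}
Set $Y=\sigma+\sup_{\tau\leqslant T}e^{-\gamma\tau}\|w(\tau)\|_{L^2(B_2)}$. By \eqref{drift}, the energy identity gives:
$$\frac12\frac{\rm d}{{\rm d}\tau}\|w\|^2+\varepsilon\|\nabla w\|^2\leqslant\|w\|\big(CYe^{\gamma\tau}+CN^{-87}\|w\|+\|G\|\big).$$
Here and below, time integrals are estimated by splitting them into intervals of length one. We obtain:
\begin{equation}\label{en1}
\|w(\tau)\|^2+\varepsilon\int_0^\tau\|\nabla w\|^2\leqslant CY^2e^{2\gamma\tau}.
\end{equation}
The vorticity $\omega=\curl w$ satisfies:
$$\partial_\tau\omega+V_\tau\cdot\nabla\omega-\varepsilon\Delta\omega=-(w+y)\cdot\nabla Z_\tau+\curl G.$$
We multiply by $\chi_R^2\omega$, where $\chi_R=\chi(\cdot/R)$. The transport term disappears, and the commutator $\varepsilon\|\omega\nabla\chi_R\|^2$ is controlled by \eqref{en1}. After an integration by parts, the last term costs $C\varepsilon^{-1}\|G\|^2$. Hence:
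\begin{equation}\label{en2}
\|\chi_R\omega(\tau)\|^2+\varepsilon\int_0^\tau\|\nabla(\chi_R\omega)\|^2\leqslant CY^2e^{2\gamma\tau}.
\end{equation}

Define $\omega^1(\tau)\in L^2_0$ by $\partial_\tau\omega^1+V\cdot\nabla\omega^1=-(w+y)\cdot\nabla Z$ and $\omega^1(0)=0$, so that $\|\omega^1\|\leqslant CYe^{\gamma\tau}$. The difference $\varrho=\chi_R\omega-\omega^1$ solves:
$$\partial_\tau\varrho+V\cdot\nabla\varrho=\dv\big[(V-V_\tau)\chi_R\omega+(Z-Z_\tau)(w+y)\big]+\varepsilon\chi_R\Delta\omega+\chi_R\curl G.$$
Let $\|\cdot\|_{-1}$ be the norm dual to $\|\nabla\cdot\|$ on $H^1_0(B_{2R})$. By Poincar\'e's inequality, the right-hand side is bounded in this norm by:
$$C\big(N^{-87}Ye^{\gamma\tau}+\varepsilon\|\nabla(\chi_R\omega)\|+\varepsilon\|\omega\|+\|G\|\big).$$
The flow of $V$ is a differential rotation. It preserves areas and $B_{2R}$, and its Lipschitz constant at time $\tau$ is at most $C(1+|\tau|)$. Duhamel's formula, \eqref{en1} and \eqref{en2} therefore give $\|\varrho\|_{-1}\leqslant CN^{-50}Ye^{\gamma\tau}$.

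Let $b\in H^1_0(B_{2R})$ solve $\Delta b=\varrho$. The field $w-K\omega^1-\nabla^\perp b$ has neither divergence nor curl in $B_R$, so it is harmonic there. Its norm in $L^2(B_2)$ is then at most $C/R$ times its norm in $L^2(B_R)$. It follows that $e=w-K\omega^1$ satisfies $\|e\|_{L^2(B_2)}\leqslant CN^{-50}Ye^{\gamma\tau}$.

Finally, $\partial_\tau\omega^1=\mathscr L\omega^1-(y+e)\cdot\nabla Z$, and $\|e^{\tau\mathscr L}\|\leqslant Ce^{\gamma\tau}$ by \eqref{semi}. Thus $\|\omega^0\|\leqslant CN^{13}\sigma e^{\gamma\tau}$ and $\|\omega^1-\omega^0\|\leqslant CN^{-37}Ye^{\gamma\tau}$. This gives $Y\leqslant CN^{13}\sigma+CN^{-37}Y$, and both estimates follow.
\end{proof}

\section{Construction of the inputs}\label{SEC:5}
We fix a triple $(q,\kappa,x_0)\in\mathscr G$ and denote by $x_*$ the point of $\varGamma_0$ closest to $x_0$. There is a constant $r_1<r_0/6$ such that $B(x_*,3r_1)\subset\widetilde\varOmega\setminus\overline{B^*}$. The following lemma, proved in the Appendix, confines a potential flow to a neighborhood of $x_*$ at a polynomial cost.

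\begin{lemma}\label{loc}
There is a linear map $\varPi$, from the bounded harmonic functions in $B(x_*,2r_1)$ to $\mathcal C^\infty(\overline\varOmega)$, such that, if $|\theta|\leqslant1$:
\begin{enumerate}
\item $\varPi\theta$ is supported in $B(x_*,2r_1)$ and $\|\varPi\theta\|_{\mathcal C^l(\overline\varOmega)}\leqslant C_lM^{1+3l}$ for every $l$;
\item $\Delta\varPi\theta$ is negligible in $\overline\varOmega$, and $\varPi\theta-\theta$ is negligible in $\overline\varOmega\cap B(x_*,4h)$.
\end{enumerate}
\end{lemma}

We use the variables defined by $x=x_0+a\zeta$ and $t=(\tau+1)/\kappa$, and we divide velocities by $\kappa a$. The viscosity becomes $\varepsilon=1/(\kappa a^2)$, which lies in the range of Section~\ref{SEC:4}, and $\mathcal F_j$ becomes a domain $\mathscr O_j\supset B_{2R}$. This scaling changes all the norms we use by a factor at most $P$.

We are going to define divergence-free fields $U_j$ in $\mathscr O_j$ that vanish on the obstacles and agree on the outer boundary. We call \emph{residual} of $U_j$ any field $f_j$ equal to $\partial_\tau U_j+U_j\cdot\nabla U_j-\varepsilon\Delta U_j$ up to a gradient. Recall that $U\cdot\nabla U=(\curl U)U^\perp$ up to a gradient.

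\subsubsection*{Carrying the vortex into the fluid}
For $-1\leqslant\tau\leqslant0$, let $m(\tau)$ move smoothly and monotonically along the normal at $x_*$, from the point corresponding to $x_*+hn$ to the origin. We take it constant near $\tau=-1$ and $\tau=0$. Let $\theta_\tau$ be the affine function that vanishes at $x_*$ and satisfies $\nabla^\perp\theta_\tau=m'(\tau)$. We set:
$$U_1=U_2=V_\tau(\cdot-m(\tau))+\nabla^\perp\varPi\theta_\tau.$$
This field vanishes in the fluid for $\tau$ close to $-1$. Up to negligible terms, the second summand is irrotational, and it equals $m'$ on the support of the first. The vorticity equation thus holds up to a negligible error in the whole simply connected domain $\varOmega$, so the residual is negligible. Since the vortex travels a physical distance of at most $3h$, we also have:
\begin{equation}\label{strain}
\int_{-1}^0\|\nabla U_j\|_{L^\infty}\dd\tau\leqslant C+ChM^7\leqslant C.
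\end{equation}

\subsubsection*{Probing the obstacles}
In $B(x_*,2r_1)$, the function $\Delta\psi_1(s)$ is negligible. Subtracting its Newtonian potential from $\psi_1(s)$, we obtain a harmonic function $\varTheta(s)$, and we set:
$$\phi_j(s)=\psi_j(s)-\varPi\varTheta(s).$$
Up to a negligible error, $e^{st}\nabla^\perp\phi_j$ still solves the Stokes equations. In $\varOmega\cap B(x_*,4h)$, both $\phi_1$ and $\phi_2-\varphi$ are negligible. By elliptic regularity, $\nabla^\perp\phi_j$ is bounded by $P$ in $H^2(\mathcal F_j)$, and its trace is smooth and bounded by $P$ in $\mathcal C^k(\varGamma_0)$.

Because of \eqref{flat}, we can only use a narrow band of frequencies around $\lambda$. Let:
$$D=N^8,\qquad\tau_1=N^{12},\qquad\eta=e^{-N^{13}},\qquad T_*=(N^{13}+2N^2)/\gamma,$$
and, for a function $g$ of $\xi$:
$$I[g](\tau)=\int_{-N^{-6}}^{N^{-6}}De^{-D^2\xi^2}e^{i\xi(\tau-\tau_1)}g(\xi)\dd\xi.$$
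Assume that $g$ is holomorphic and bounded by $P$ for $|\xi|\leqslant2N^{-6}$. We move the segment to $\imag\xi=\pm1/D$, according to the sign of $\tau-\tau_1$. The Gaussian factor is $O(e^{-N^4})$ on the vertical sides, and $\tau_1/D=N^4$. Hence:
\begin{subequations}
\begin{equation}\label{tail}
|I[g](\tau)|\leqslant Pe^{-N^4}\qquad\text{for }\tau\leqslant1\text{ and for }\tau\geqslant2\tau_1.
\end{equation}
Integrating against $e^{i\mu(\tau-\tau_1)}$ over $(0,2\tau_1)$ produces the kernel $2\sin((\xi+\mu)\tau_1)/(\xi+\mu)$. The same deformation, applied to each exponential in the sine, gives with the residue theorem:
\begin{equation}\label{reson}
\int_0^{2\tau_1}e^{i\mu(\tau-\tau_1)}I[g](\tau)\dd\tau=O(Pe^{-N^4})+\begin{cases}2\pi Dg(0)&\text{if }\mu=0,\\0&\text{if }\mu=2\imag\lambda.\end{cases}
\end{equation}
\end{subequations}

Let $\chi_1(\tau)$ be a cutoff supported in $(0,T_*+1)$, equal to $1$ on $[1,T_*]$, with uniformly bounded derivatives. For $0\leqslant\tau\leqslant T_*+1$, we define:
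$$W_j(\tau,\zeta)=\eta\,\chi_1(\tau)\real\Big(e^{\lambda\tau}I\big[\nabla_\zeta^\perp\phi_j\big(\kappa(\lambda+i\xi),x_0+a\zeta\big)\big](\tau)\Big),\qquad U_j=V_\tau(\cdot-m_j(\tau))+W_j,$$
where $m_1=0$ and $m_2(\tau)=\int_0^\tau W_2(\tau',0)\dd\tau'$. We have $\|W_j\|_{H^2}\leqslant P\eta e^{\gamma\tau}$. Using this for $\tau\leqslant2\tau_1$, and \eqref{tail} together with $\eta e^{\gamma T_*}=e^{2N^2}$ afterwards, we find on the whole interval:
\begin{equation}\label{tiny}
\|W_j\|_{H^2}+|m_j|+\|U_j-V_\tau\|_{H^2}\leqslant e^{-N^4/2}.
\end{equation}

Set $y_1=0$ and $y_2=W_2-W_2(\tau,0)$. We claim that:
\begin{equation}\label{resid}
\|f_j-Z_\tau y_j^\perp\|\leqslant e^{-N^3}\eta e^{\gamma\tau}\qquad\text{for }0\leqslant\tau\leqslant T_*.
\end{equation}
Indeed, $W_1$ and $\curl W_2$ are negligible on the support of the vortex. The motion of the vortex and its interaction with $W_j$ therefore contribute $Z_\tau(\cdot-m_j)y_j^\perp$, up to a gradient and a negligible term. Removing the shift $m_j$ and discarding $W_j\cdot\nabla W_j$ costs at most $Pe^{-N^4/2}\eta e^{\gamma\tau}$, by \eqref{tiny}. The term containing $\chi_1'$ is handled by \eqref{tail}. All the other terms are negligible, which is enough since $M=N^{14}$.

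\subsubsection*{The family of inputs}
Let $v$ be the common trace of $U_1$ and $U_2$ on the outer boundary, written in the original variables and extended by zero for $\tau\geqslant T_*+1$. Since $(T_*+2)/\kappa<1$, it is an input, and $\|v\|_{\mathcal C^k}\leqslant P$. It depends on $\mathcal O_1$ and on the triple, but not on $\mathcal O_2$. We denote by $\mathscr V_N(\mathcal O_1)$ the set of the inputs obtained from all the triples of $\mathscr G$, with the vortex $V$ and with its mirror image $-V$. It has at most $P$ elements.

\section{H\"older stability}\label{SEC:6}
\begin{theorem}\label{main}
There exist $\beta>0$, depending only on $k$, and $\rho_0>0$, depending only on $\varOmega,\varSigma,r_0,k$, with the following property. For every admissible $\mathcal O_1$ and every $0<\rho\leqslant\rho_0$, there is a set $\mathscr V$ of at most $\rho^{-\beta}$ inputs, each satisfying $\|v\|_{\mathcal C^k}\leqslant\rho^{-\beta}$, such that for every admissible $\mathcal O_2$:
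$$d_H(\partial\mathcal O_1,\partial\mathcal O_2)\geqslant\rho\quad\Longrightarrow\quad\max_{v\in\mathscr V}\|\varLambda_{\mathcal O_1}(v)-\varLambda_{\mathcal O_2}(v)\|_\varSigma\geqslant\rho^\beta.$$
\end{theorem}
\begin{proof}
Let $N=\lceil\rho^{-2}\rceil$ and $\mathscr V=\mathscr V_N(\mathcal O_1)$. We select the triple given by Proposition~\ref{signal}. We assume that the maximum in \eqref{low} is achieved by $\partial_z^2\varphi$, and we use the vortex $V$. The other case is the mirror image of this one and uses $-V$. Let $\sigma=\eta a^2H$, so that $\eta e^{-2N^2}\leqslant\sigma\leqslant P\eta$. We define the observation time $T$ by:
$$\sigma e^{\gamma T}=N^{-b},$$
where $b$ will be taken large compared with the exponents of the factors $P$ below, none of which depends on $b$. For $N$ large, $N^{13}\leqslant T\leqslant T_*$.

\medskip\noindent\emph{Step 1: the unstable mode is excited.}
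By \eqref{flat}, $|y_2|\leqslant C\sigma e^{\gamma\tau}|\zeta|$ in $B_{2\sqrt R}$. Let $\omega^0$ be associated with $y=y_2$ as in Proposition~\ref{robust}, and set:
$$A=\int_0^{2\tau_1}e^{-\lambda\tau}\ell(-y_2\cdot\nabla Z)\dd\tau.$$
In $B_2$, the function $\phi_2$ is harmonic and equal to $\varphi$, up to negligible terms. We apply \eqref{couple}, remove $\chi_1$ by means of \eqref{tail}, and write the real part in $W_2$ as a half-sum of two conjugate terms. These correspond to the two cases of \eqref{reson}, so that:
$$A=\pi c_*D\,\eta a^2\,\partial_z^2\varphi(\kappa\lambda,x_0)+O(P\eta e^{-N^4}).$$
In particular, $|A|\geqslant\sigma$. By \eqref{tail}, $\|y_2\|_{L^2(B_2)}\leqslant e^{-N^3}\sigma e^{\gamma\tau}$ for $\tau\geqslant2\tau_1$. Since $\gamma>1/8$ and $T-2\tau_1\to\infty$, estimate \eqref{semi} gives, in $L^2$:
\begin{equation}\label{mode}
\omega^0(\tau)=2\real\big(Ae^{\lambda\tau}\omega_\lambda\big)+o(N^{-b})\qquad\text{for }T-1\leqslant\tau\leqslant T.
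\end{equation}

\medskip\noindent\emph{Step 2: the exact solutions.}
Let $u_j=U_j+w_j$ be the rescaled solution of \eqref{NS} with the obstacle $\mathcal O_j$ and the selected input. The field $w_j$ vanishes on $\partial\mathscr O_j$ and at $\tau=-1$, and:
$$\partial_\tau w_j-\varepsilon\Delta w_j+U_j\cdot\nabla w_j+w_j\cdot\nabla U_j+w_j\cdot\nabla w_j+\nabla p=-f_j.$$
The two-dimensional interpolation inequalities give $\|w_j\cdot\nabla w_j\|\leqslant P\|w_j\|\|w_j\|_{H^2}$ and:
$$\|U_j\cdot\nabla w_j+w_j\cdot\nabla U_j\|\leqslant P\|U_j\|_{H^2}\|w_j\|^{1/2}\|w_j\|_{H^2}^{1/2},\qquad\text{with }\|U_j\|_{H^2}\leqslant P.$$
We test the equation with the image of $w_j$ under the Stokes operator. As long as $\|w_j\|\leqslant1/P$, we obtain:
\begin{equation}\label{H1}
\frac{\rm d}{{\rm d}\tau}\|\nabla w_j\|^2+\frac1P\big(\|w_j\|_{H^2}^2+\|\partial_\tau w_j\|^2\big)\leqslant P\big(\|w_j\|^2+\|f_j\|^2\big).
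\end{equation}
On $[-1,0]$, the energy inequality and \eqref{strain} show that $\|w_j\|$ is negligible. By \eqref{H1}, so is $\|w_j(0)\|_{H^1}$.

Let $[0,T']\subset[0,T]$ be the largest interval on which $\|w_j\|\leqslant N^{14}\sigma e^{\gamma\tau}$. For $b$ large, \eqref{H1} holds on this interval. With \eqref{resid}, it gives:
$$\int_0^\tau\big(\|w_j\|^2_{H^2}+\|\partial_\tau w_j\|^2\big)\leqslant P\sigma^2e^{2\gamma\tau}.$$
The field $w_j$ solves the equation of Proposition~\ref{robust} with $y=y_j$ and:
$$G=-(f_j-Z_\tau y_j^\perp)-(U_j-V_\tau)\cdot\nabla w_j-w_j\cdot\nabla(U_j-V_\tau)-w_j\cdot\nabla w_j.$$
By \eqref{tiny} and \eqref{resid}, for $b$ large:
$$\|G\|_{L^2((0,\tau)\times\mathscr O_j)}\leqslant\big(e^{-N^2}+PN^{-b}\big)\sigma e^{\gamma\tau}\leqslant\varepsilon\sigma e^{\gamma\tau}.$$
Proposition~\ref{robust} improves the factor $N^{14}$ into $CN^{13}$, hence $T'=T$. For $\tau\leqslant T$, it also yields:
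\begin{equation}\label{final}
\|w_1\|+\|w_2\|\leqslant CN^{13-b}\qquad\text{and}\qquad\|w_2-w_1-K\omega^0\|_{L^2(B_2)}\leqslant CN^{-24-b}.
\end{equation}

\medskip\noindent\emph{Step 3: the force on $\varSigma$.}
Consider the complex test field $X=\nabla^\perp\varPi(\zeta^2)$. It is divergence-free and bounded by $P$ in $\mathcal C^1$. It vanishes near the obstacles, and its trace is supported in the rescaled arc $\varSigma$, where it has zero flux. Let $\mathscr T$ be the difference of the two rescaled Cauchy forces. Since $u_1=u_2$ on the outer boundary, Green's formula gives:
$$\int_\varSigma\mathscr T\cdot X=\int\partial_\tau(u_2-u_1)\cdot X-\varepsilon\int(u_2-u_1)\cdot\Delta X-\int(u_2\otimes u_2-u_1\otimes u_1):\nabla X.$$
We extend the velocities by zero in the obstacles. Then $u_2-u_1$ has a stream function in $H^2_0$, and $\curl X$ is negligible. The first two terms on the right are therefore negligible in $L^2(T-1,T)$.

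In the last term, we write $u_j=V_\tau+w_j+(U_j-V_\tau)$. On the support of $V_\tau$, the matrix $\nabla X$ equals the constant $\nabla\nabla^\perp\zeta^2$ up to a negligible error. The terms that are quadratic in $w_j$ are $O(PN^{-2b})$. By \eqref{drift}, \eqref{tiny} and \eqref{final}, for $b$ large, the last term is equal to:
$$-\int(V\otimes K\omega^0+K\omega^0\otimes V):\nabla\nabla^\perp\zeta^2+o(N^{-b}).$$
By \eqref{mode}, \eqref{mom} and Proposition~\ref{vortex}, on $[T-1,T]$ this is:
$$\overline{\lambda Ae^{\lambda\tau}}\int\overline{\omega_\lambda}\,\zeta^2+o(N^{-b}),$$
whose modulus is at least $cN^{-b}$. Returning to the original variables, we get $\|\varLambda_{\mathcal O_1}(v)-\varLambda_{\mathcal O_2}(v)\|_\varSigma\geqslant N^{-b}/P$. Since $b$ depends only on $k$ and $N\leqslant2\rho^{-2}$, the theorem is proved.
\end{proof}

With $\rho=\min(d,\rho_0)$, the theorem gives $\delta(\mathcal O_1,\mathcal O_2)\geqslant\rho^\beta$. As $d$ is at most the diameter of $\varOmega$, we deduce:

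\begin{cor}\label{holder}
Estimate \eqref{goal} holds with $\alpha=1/\beta$ for all admissible $\mathcal O_1$ and $\mathcal O_2$.
\end{cor}

\section{Comparison with the Stokes problem}
We finally verify that the gain comes from the convective term, and not from the time dependence or from the definition of $\delta$. Let $\delta_S$ be defined as in \eqref{delta}, after removing $u\cdot\nabla u$ from \eqref{NS}. The following example is in the spirit of \cite{Man,DR}.

\begin{prop}\label{stokes}
Let $\varOmega$ be the unit disk and $r_0=1/8$. For every large integer $m$, there are admissible obstacles with $d_H(\partial\mathcal O_1,\partial\mathcal O_2)\geqslant m^{-3}$ and $\delta_S(\mathcal O_1,\mathcal O_2)\leqslant Ce^{-cm}$, even if $\varSigma$ is replaced by $\varGamma_0$. Their stationary Stokes operators differ by at most $Ce^{-cm}$ as well.
\end{prop}
\begin{proof}
Let $\mathcal O^\mu=\{r<1/4+m^{-3}\cos m(\vartheta-\mu)\}$, and take $\mathcal O_1=\mathcal O^0$ and $\mathcal O_2=\mathcal O^{\pi/m}$. For $\real s\geqslant0$, consider Problem \eqref{res} in $\varOmega$ with $q=0$, the obstacle $\mathcal O^\mu$ and a prescribed boundary velocity $g$. We pull the stream function back by $(r,\vartheta)\mapsto(r,\vartheta+\mu\chi_2(r))$, where $\chi_2=1$ for $r\leqslant1/2$ and $\chi_2=0$ for $r\geqslant3/4$. The function space becomes independent of $\mu$, and the two integrals in \eqref{res} become polynomials in $\mu$.

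For real $|\mu|\leqslant1$, the problem is uniformly coercive for the norm $(|s|\|\nabla\psi\|^2+\|\Delta\psi\|^2)^{1/2}$. It remains so for $|\imag\mu|\leqslant c$, with $c$ independent of $s$ and $m$. The restriction of the solution to $\{r>3/4\}$ is thus holomorphic in $\mu$, and bounded in $H^2$ by $C(1+|s|)^{1/2}\|g\|_{H^{1/2}}$. Being $2\pi/m$-periodic, it varies by at most $Ce^{-cm}$ times this bound along the real axis. By elliptic regularity near $\varGamma_0$, the two Cauchy forces differ by at most $Ce^{-cm}(1+|s|)^{3/2}\|g\|_{H^{1/2}}$ in $L^2(\varGamma_0)$ modulo $n$. We conclude by taking $s=0$ in the stationary case. In the other case, we extend the input to $t>1$ and use the Laplace transform on $\real s=1$.
\end{proof}

\section{Conclusion}
By letting an unstable vortex amplify the signal inside the fluid, we have shown that obstacles depend in a H\"older continuous way on the Navier--Stokes measurements made on any arc, whereas the dependence is at best logarithmic for the Stokes equations. The result has limits, which suggest the following questions:
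\begin{enumerate}
\item Noise on the input. The size of our inputs, their number and the accuracy required on the force are polynomial in $1/\rho$. However, the cancellation at the vortex requires the inputs to be applied with exponential accuracy, and the exponent $\beta$ is very large. We make no claim when the inputs are noisy too.
\item Reconstruction. The set $\mathscr V$ depends on the obstacle being tested, so Theorem~\ref{main} validates or rejects a candidate but is not an algorithm. It would be interesting to use the vortex adaptively, in order to obtain the many digits that methods based on moments, such as those of \cite{Mun}, require.
\item Dimension three. We have relied on circular flows, which are well localized exact solutions. A substitute for them remains to be found.
\end{enumerate}

\appendix
\section{Localization of harmonic functions}
\begin{proof}[Proof of Lemma~\ref{loc}]
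Let $z_*=x_*+r_0n$ and $E(z)=(x_*-z_*)/(z-z_*)$. By the exterior disk condition with radius $2r_0$, we have $|E|\leqslant1$ in $\overline\varOmega$ and $|E|\leqslant1-c$ in $\overline\varOmega\setminus B(x_*,r_1)$. Define the rational function $f$ by:
$$1-f=\sum_{j=-M}^M(-1)^jb_jE^{Mj^2},\qquad b_j=\binom{2M}{M+j}\Big/\binom{2M}{M}\leqslant1.$$
The term $j=0$ equals $1$, so $f$ contains only powers of $E$ between $M$ and $M^3$. Hence $\|f\|_{\mathcal C^l(\overline\varOmega)}\leqslant C_lM^{1+3l}$, and $f$ is negligible in $\overline\varOmega\setminus B(x_*,r_1)$.

For $|z-x_*|\leqslant cM^{-3}$, we can write $E=e^\mu$ with $M^3|\mu|\leqslant1$. A finite difference of order $2M$ annihilates the polynomials of lower degree, so $\sum_j(-1)^jb_jj^{2l}=0$ for $l<M$. Expanding the exponentials, we get:
$$|1-f|\leqslant(2M+1)\sum_{l\geqslant M}\frac1{l!}.$$
By Cauchy's estimates, $1-f$ is negligible in $B(x_*,4h)$.

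A harmonic function $\theta$ in $B(x_*,2r_1)$ is uniquely written as $\theta_++\theta_-$, with $\theta_+$ holomorphic, $\theta_-$ antiholomorphic and $\theta_+(x_*)=\theta_-(x_*)$. The map $\varPi\theta=\chi((\cdot-x_*)/r_1)\,(f\theta_++\bar f\theta_-)$ preserves real functions and has the required properties.
\end{proof}

\end{document}
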